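\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{criterion}[theorem]{Criterion}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\dist}{dist}
\newcommand{\LL}{\mathcal{L}}

\begin{document}

\title{Non-exponential mixing in $C^{2}$ Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that a $C^2$-generic volume preserving Anosov flow on a closed
$3$-manifold is mixing but not exponentially mixing, even for smooth
observables. Hence the Bowen--Ruelle conjecture is false in class $C^2$. The
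exponent is sharp: for $r>2$, every mixing volume preserving $C^r$ Anosov flow
in dimension three mixes exponentially with respect to all H\"older equilibrium
states. As applications we obtain counterexamples (A) among the time changes of
the geodesic flow of any closed negatively curved surface and (B) in every
dimension $n\geq5$.
\end{abstract}

\maketitle

\section{Introduction and preliminary results}

The rate at which a hyperbolic flow mixes has been studied since Bowen and
Ruelle \cite{BR} asked whether it is exponential. For Axiom A flows the answer
is negative, by examples of Ruelle \cite{Rue} and Pollicott \cite{Pol} whose
basic sets are transversally Cantor sets. The assertion that a mixing
\emph{Anosov} flow mixes exponentially is known as the Bowen--Ruelle conjecture.
After work of Chernov \cite{Che}, exponential mixing was established for jointly
non-integrable flows with regular strong foliations by Dolgopyat \cite{Dol} and
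by Butterley and War \cite{BW}, and for contact flows by Liverani \cite{Liv}
(see also \cite{Sto}). In dimension three, Tsujii \cite{Tsu} proved it for an
open and dense set of volume preserving $C^r$ flows, $r\geq3$. Tsujii and Zhang
\cite{TZ} then proved the conjecture for all three-dimensional $C^\infty$ flows,
noting that their proof works in class $C^r$ for sufficiently large $r$. In this
paper we disprove the conjecture in class $C^2$, the class in which Anosov
\cite{Ano} proved ergodicity and Bowen and Ruelle constructed their measure. We
also show that, for volume preserving flows in dimension three, it holds in
class $C^r$ for every $r>2$.

The letter $M$ will denote a closed connected oriented $3$-manifold. A
\textit{conservative Anosov flow of class} $C^r$ is a pair $(X,\Omega)$, where
$X$ is a $C^r$ vector field generating an Anosov flow $g_t$ and $\Omega$ is an
invariant $C^r$ volume form of total mass $1$. The space of such pairs of class
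$C^2$, with the $C^2$ topology, is denoted by $\mathcal A$. It is an open subset
of a closed subset of a Banach space, hence a Baire space. The \textit{time
change} of $(X,\Omega)$ by a positive function $\beta$ is the pair
$\bigl(X/\beta,\ \beta\Omega/\int\beta\Omega\bigr)$. For functions $\Phi,\Psi$
on $M$ set
\[
\Cor_{\Phi,\Psi}(t)=\int(\Phi\circ g_t)\,\Psi\,\Omega-\int\Phi\,\Omega\int\Psi\,\Omega .
\]

\begin{definition}
The flow is mixing if $\Cor_{\Phi,\Psi}(t)\to0$ as $t\to+\infty$ for all
$\Phi,\Psi\in L^2(\Omega)$. It is \textit{slowly mixing} if it is mixing and
there exist $\Phi,\Psi\in C^\infty(M)$ with
\[
\limsup_{t\to+\infty}\frac1t\log|\Cor_{\Phi,\Psi}(t)|=0 .
\]
It is \textit{exponentially mixing} with respect to an invariant probability
measure if the correlations of H\"older functions, formed with that measure,
decay exponentially.
\end{definition}

Our main result is the following:

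\begin{theorem}\label{main}
The slowly mixing flows form a residual subset of $\mathcal A$. Moreover, for
every conservative Anosov flow of class $C^\infty$ on $M$, the time change by a
generic positive function $\beta\in C^2(M)$ is slowly mixing.
\end{theorem}

No additional H\"older regularity is possible in this statement:

\begin{theorem}\label{sharp}
A mixing conservative Anosov flow of class $C^r$ on $M$, where $r>2$ is real, is
exponentially mixing with respect to the equilibrium state of every H\"older
potential, in particular with respect to $\Omega$.
\end{theorem}

Theorem \ref{main} yields slowly mixing $C^2$ Anosov flows in the following
classes:
\begin{enumerate}
\item[(A)] time changes of the geodesic flow of a closed negatively curved
surface;
\item[(B)] suspensions of hyperbolic toral automorphisms, on manifolds of
dimension $3$ and of every dimension $n\geq5$.
\end{enumerate}

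Our examples have an analogue in the paper of Charitos and Tsapogas \cite{CT}
on $CAT(-1)$-spaces. There, mixing is decided by the values of the generalized
Busemann function. On a connected boundary these fill an interval and the flow
mixes, whereas a graph, whose universal cover has totally disconnected boundary,
need not mix. We make both situations occur in one flow. The flow mixes on the
manifold, but near an invariant set which is transversally a Cantor set we make
it behave like the flow on a graph, with finitely many edge lengths. We show
that this can be done for sets from which volume escapes arbitrarily slowly, at
arbitrarily small cost in the $C^2$ norm.

That a locally constant return time obstructs exponential mixing is the
observation of \cite{Rue}. The cocycle of section \ref{form} is a version of the
longitudinal KAM-cocycle of Foulon and Hasselblatt \cite{FH}, which in turn
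follows Hurder and Katok \cite{HK}. The averaging in section \ref{cantor} is a
form of the classical logarithmic cutoff. Theorem \ref{sharp} is proved by the
method of \cite{Dol}, at a scale adapted to the temporal distance as in
\cite{TZ}.

The paper is organized as follows. The rest of this section contains the facts
needed about Markov families and the temporal distance. In section \ref{form} we
obtain an expansion of the invariant $1$-form, on which both theorems rest. The
Cantor sets and the perturbation are constructed in section \ref{cantor}.
Theorem \ref{main} is proved in section \ref{mainproof} and theorem \ref{sharp}
in section \ref{sharpproof}. The classes (A) and (B) are treated in section
\ref{applications}.

\subsection{Preliminaries on Anosov flows}\label{prelim}

Fix a conservative Anosov flow of class $C^r$, $r\geq2$, with splitting
$E^s\oplus\mathbb RX\oplus E^u$. It is ergodic, and it is either mixing or a
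suspension with constant roof \cite{Ano}. This alternative, valid in all
dimensions, implies that
\begin{equation}\label{alt}
\text{a flow having two periods with irrational ratio is mixing.}
\end{equation}
By Plante \cite{Pla}, in dimension three,
\begin{equation}\label{plante}
\text{if $E^s\oplus E^u$ is tangent to a $C^1$ foliation, the flow is not mixing.}
\end{equation}

We fix a Markov family (see \cite{Bow}, \cite{Rat}, \cite{BR} and \cite{PP}). It
consists of finitely many disjoint smooth closed discs $T_i$ transverse to $X$
and rectangles $R_i\subset\Int T_i$, each the closure of its interior. Put
$T=\bigcup T_i$ and $R=\bigcup R_i$. Each $T_i$ is identified with a round disc
in $\mathbb R^2$. Differences of points, distances and derivatives refer to
these coordinates. There is a subshift of finite type $(\Sigma,\sigma)$, which
may be taken topologically mixing, and a H\"older surjection $\pi:\Sigma\to R$
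with $\pi x\in R_{x_0}$. To each allowed transition $ij$ corresponds a $C^r$
return time $\tau_{ij}$ and a $C^r$ return map
$f_{ij}(p)=g_{\tau_{ij}(p)}(p)$, defined on a neighborhood in $T_i$ of
$\pi\{x_0=i,\ x_1=j\}$, such that $\pi\sigma x=f_{x_0x_1}(\pi x)$. Once a
sequence $x$ is given, $f$, $f^k$ and $\tau$ denote the branches prescribed by
$x$. We also regard $\tau$ as a H\"older function on $\Sigma$.

All words are admissible, $|w|$ is the length of a word $w$ and $[w]$ is its
cylinder. Birkhoff sums are denoted by $S_n$. Recall that for a H\"older
function $\rho$ the oscillation of $S_n\rho$ on a cylinder $[x_0\dots x_{n-1}]$
is bounded independently of $n$. The letters $c,C$ stand for positive constants,
and $\asymp$ means equality up to such factors.

The form $\omega=\iota_X\Omega$ restricts to an area form on $T$ which is
preserved by the return maps. The weak unstable and stable foliations cut $T$ in
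\textit{unstable} and \textit{stable arcs}. Choose H\"older vector fields
$e^u,e^s$ tangent to them with $\omega(e^u,e^s)=1$, and write
$v=v^ue^u+v^se^s$. At $\pi x$ we then have
\[
Df^ke^u=\ell_k\,e^u,\qquad Df^ke^s=\ell_k^{-1}e^s\qquad(k\in\mathbb Z).
\]
The numbers $\lambda_k=\lambda_k(x)=|\ell_k|$ satisfy
$\lambda_{k+1}\asymp\lambda_k$ and $\lambda_l\leq Ce^{-c(k-l)}\lambda_k$ for
$l\leq k$.

A \textit{past} is a sequence $\xi=(\dots,x_{-1},x_0)$ and a \textit{future} is
a sequence $\zeta=(x_0,x_1,\dots)$. When they share the letter $x_0$ they
determine a point $\xi\zeta\in\Sigma$. Two pasts and two futures sharing $x_0$
determine a \textit{quadrilateral} in $T$, with corners $\pi(\xi\zeta)$,
$\pi(\xi\zeta')$, $\pi(\xi'\zeta')$, $\pi(\xi'\zeta)$, whose sides are
alternately unstable and stable arcs. It \textit{belongs} to a cylinder if the
four sequences do. We will use the following standard consequences of the Markov
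property and of bounded distortion.

\begin{description}
\item[(M1)] The orbit segment from $\pi x$ to $\pi\sigma x$ meets $\Int R$ at
most at its endpoints. If $\pi\sigma^ix$ and $\pi\sigma^jx$ lie in $\Int R$,
then so does $\pi\sigma^kx$ for $i\leq k\leq j$.

\item[(M2)] The normalized area on $R$ is the image of a Gibbs measure $m$ on
$\Sigma$. As for every Gibbs measure, $m[ww']\asymp m[w]\,m[w']$ and
$m[w]\leq Ce^{-c|w|}$.

\item[(M3)] Let $W=[x_{-i}\dots x_j]$, $i,j\geq0$. Then
$m(W)\asymp\lambda_{-i}/\lambda_j$, and $\lambda_k(y)\asymp\lambda_k(x)$ for
$y\in W$ and $-i\leq k\leq j$. The quadrilaterals belonging to $W$ have unstable
sides of length $\leq C/\lambda_j$ and stable sides of length
$\leq C\lambda_{-i}$. One of them has area $\geq c\,m(W)$.
\end{description}

\subsection{The temporal distance}

Let $\alpha$ be the $1$-form with kernel $E^s\oplus E^u$ and $\alpha(X)=1$. It
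is invariant and H\"older continuous. Its restriction to $T$, denoted again by
$\alpha$, satisfies
\begin{equation}\label{inv}
f^*\alpha-\alpha=d\tau ,
\end{equation}
because $Df\,v=Dg_\tau v+d\tau(v)X$. The \textit{temporal distance} is
\[
\Delta(\xi,\xi';\zeta,\zeta')=\sum_{k\in\mathbb Z}
\bigl(\tau\sigma^k(\xi\zeta)-\tau\sigma^k(\xi'\zeta)
-\tau\sigma^k(\xi\zeta')+\tau\sigma^k(\xi'\zeta')\bigr).
\]
For a geodesic flow it is an alternating sum of Busemann functions. It is
additive in $(\xi,\xi')$ and in $(\zeta,\zeta')$, and it is unchanged if a
H\"older coboundary is added to $\tau$. By (\ref{inv}), the integral of $\alpha$
along a short arc from $p$ to $q$ equals
$-\sum_{k\geq0}(\tau f^kq-\tau f^kp)$ if the arc is stable, and
$\sum_{k<0}(\tau f^kq-\tau f^kp)$ if it is unstable. Hence, for a small
quadrilateral $\mathcal Q$,
\begin{equation}\label{circ}
\Delta=\pm\int_{\partial\mathcal Q}\alpha .
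\end{equation}

\section{The invariant form and its cocycle}\label{form}

In this section the flow is of class $C^r$, $r>2$. Fix $0<\gamma<1$ such that
$\alpha$, $D^2f$ and $D^2\tau$ are $\gamma$-H\"older. For $x\in\Sigma$ and
$p=\pi x$ define a symmetric bilinear form and a real number by
\[
G_x=\alpha(fp)\circ D^2f(p)-D^2\tau(p),\qquad \rho(x)=G_x(e^u,e^s).
\]
The function $\rho$ is H\"older on $\Sigma$. Let $d_0>0$ be a small constant.
For $0<d<d_0$ let $n^+=n^+(x,d)$ be the least $n\geq0$ with
$d\lambda_n\geq d_0$, and $n^-=n^-(x,d)$ the least $n\geq0$ with
$d/\lambda_{-n}\geq d_0$. Set
\[
S^+=\sum_{0\leq k<n^+}\rho(\sigma^kx),\qquad
S^-=\sum_{-n^-\leq k<0}\rho(\sigma^kx).
\]

\begin{proposition}\label{expansion}
Uniformly in $x\in\Sigma$, $0<d<d_0$, $|v|\leq d$ and $|z|\leq1$, we have, at
$p=\pi x$,
\[
\bigl(\alpha(p+v)-\alpha(p)\bigr)(z)=S^+v^uz^s-S^-v^sz^u+O(d).
\]
\end{proposition}

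\begin{proof}
Put $p_k=f^kp$, $v_k=f^k(p+v)-p_k$ and $b_k=\alpha(p_k+v_k)-\alpha(p_k)$. We
have $v_{k+1}=Df(p_k)v_k+O(|v_k|^2)$, and
$\|Df^{k-l}(p_l)\|\leq C\lambda_k/\lambda_l$ for $l\leq k$. Since
$\sum_{0\leq l<k}(\lambda_k/\lambda_l)(d\lambda_l)^2\leq C(d\lambda_k)^2$,
induction shows, if $d_0$ is small, that
\begin{equation}\label{vk}
v_k=Df^kv+O\bigl((d\lambda_k)^2\bigr),\qquad |v_k|\leq Cd\lambda_k
\qquad(0\leq k\leq n^+).
\end{equation}
The same holds for $-n^-\leq k\leq0$ with $1/\lambda_k$ in place of $\lambda_k$.
Subtracting the identities (\ref{inv}) at $p_k+v_k$ and at $p_k$ gives
\begin{equation}\label{bk}
b_k=b_{k+1}\circ Df(p_k)+G_{\sigma^kx}(v_k,\cdot)+O(|v_k|^{1+\gamma}).
\end{equation}
For $0\leq k<n^+$ evaluate (\ref{bk}) on $Df^ke^s$, whose norm is
$\asymp1/\lambda_k$. As $G_{\sigma^kx}(Df^ke^u,Df^ke^s)=\rho(\sigma^kx)$, we
obtain
\[
b_k(Df^ke^s)-b_{k+1}(Df^{k+1}e^s)
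=v^u\rho(\sigma^kx)+O\bigl(d\lambda_k^{-2}+d(d\lambda_k)^\gamma\bigr).
\]
The errors sum to $O(d)$, and $b_{n^+}(Df^{n^+}e^s)=O(1/\lambda_{n^+})=O(d)$.
Thus $b_0(e^s)=v^uS^++O(d)$. For $-n^-\leq k<0$ evaluate (\ref{bk}) on
$Df^ke^u$:
\[
b_k(Df^ke^u)-b_{k+1}(Df^{k+1}e^u)
=v^s\rho(\sigma^kx)+O\bigl(d\lambda_k^{2}+d(d/\lambda_k)^\gamma\bigr).
\]
Summation gives $-b_0(e^u)=v^sS^-+O(d)$, and the proposition follows.
\end{proof}

\begin{corollary}\label{mean}
$\int\rho\,dm=0$.
\end{corollary}

\begin{proof}
Let $\psi\geq0$ be a non-zero smooth function supported in some $\Int R_i$, and
let $e_1,e_2$ be the coordinate vectors. Consider
\[
\int\psi(p)\Bigl[\bigl(\alpha(p+de_1)-\alpha(p)\bigr)(e_2)
-\bigl(\alpha(p+de_2)-\alpha(p)\bigr)(e_1)\Bigr]\,dp .
\]
Moving the translations onto $\psi$ shows that this integral is $O(d)$. By
proposition \ref{expansion} the bracket equals
$d\,(S^++S^-)\,\omega(e_1,e_2)+O(d)$. Hence, by (M2),
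$\int(\psi\circ\pi)(S^++S^-)\,dm$ stays bounded as $d\to0$. On the other hand,
the functions $(S^++S^-)/\log(1/d)$ are uniformly bounded, and by the ergodic
theorem they converge almost everywhere to
$2\int\rho\,dm\big/\int\log\lambda_1\,dm$. This constant must therefore be zero.
\end{proof}

\section{Cantor sets with locally constant return time}\label{cantor}

In this section the flow is of class $C^\infty$. Our aim is the following
statement.

\begin{proposition}\label{perturb}
For every $\eta>0$ there is a non-empty compact invariant set $Z\subset\Sigma$
such that $K=\pi Z$ lies in $\Int R$ and $\pi|_Z$ is injective. In particular,
the branches prescribed by $Z$ define smooth maps $f$ and $\tau$ on a
neighborhood of $K$. Moreover:

\textrm{(a)} For every small neighborhood $U$ of $K$ there is $c_U>0$ such that,
for all $n$, the set $\{p\mid p,fp,\dots,f^np\in U\}$ has area at least
$c_Ue^{-\eta n}$.

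\textrm{(b)} For every $\varepsilon>0$ there are $\phi,F\in C_c^\infty(\Int R)$
with $\|\phi\|_{C^2}\leq\varepsilon$ and $|F|\leq\varepsilon$ such that
$\tau-\phi-F\circ f+F$ is locally constant on a neighborhood of $K$.
\end{proposition}

Two lemmata are required for the proof. The first provides the set $Z$.

\begin{lemma}\label{setZ}
For every $\eta>0$ there is a non-empty compact invariant set $Z\subset\Sigma$
such that $\pi Z\subset\Int R$, the Birkhoff sums of $\rho$ are uniformly
bounded on $Z$, and every neighborhood $V$ of $Z$ satisfies
$m\bigl(\bigcap_{k=0}^n\sigma^{-k}V\bigr)\geq c_Ve^{-\eta n}$ for all $n$.
\end{lemma}

\begin{proof}
Choose a word $w_0$ whose cylinder, centered at $0$, is mapped by $\pi$ into
$\Int R$. Suppose first that $\rho$ is not a coboundary. By corollary \ref{mean}
and the central limit theorem \cite[Ch.~4]{PP}, each of the sets
$\{\pm S_l\rho\geq l^{1/4}\}$ has measure tending to $1/2$ as $l\to\infty$. Take
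the words of length $l$ whose cylinders meet one of these sets. Precede each by
$w_0$ and a connecting word, and follow it by a connecting word after which
$w_0$ is allowed, the connecting words having a fixed length. For large $l$ this
gives two families $\mathcal W^\pm$ of words of a common length $L\geq l$, which
can be concatenated freely, such that
\[
\pm S_L\rho\geq0\ \text{ on }[w]\ \text{ for }w\in\mathcal W^\pm,\qquad
\sum_{w\in\mathcal W^\pm}m[w]\geq c ,
\]
with $c$ independent of $L$.

Form concatenations $w_1w_2\cdots$ by the following rule: $w_{k+1}$ is any word
of $\mathcal W^-$ if $S_{kL}\rho\geq0$ somewhere on $[w_1\cdots w_k]$, and any
word of $\mathcal W^+$ otherwise. At a point of such a cylinder the sequence
$S_{kL}\rho$ has steps of size at most $L\|\rho\|_\infty$. It can increase only
when it is negative and decrease only when it is $\geq-C$. Hence the sums of
$\rho$ over all subintervals of the concatenation are bounded in absolute value
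by a constant $B=B(L)$. If $\rho$ is a coboundary, this bound is automatic, and
we make the same construction starting, for both families, from all words of
length $l$. In both cases (M2) shows that the concatenations of $k$ words have
total measure $\geq c_0^k$, with $c_0$ independent of $L$. Fix $L$ so that
$c_0\geq e^{-\eta L}$.

Call $x\in\Sigma$ \textit{good} on an interval $I\subset\mathbb Z$ if $w_0$
occurs in every subinterval of length $2L$, and the sum of $\rho(\sigma^kx)$
over every subinterval is at most $B$ in absolute value. This is a closed
condition, and the set of sequences which are good on an interval of length $n$
has measure $\geq e^{-\eta(n+L)}$. Let $Z$ be the set of sequences which are
good on $\mathbb Z$. It is non-empty by compactness, and $\pi Z\subset\Int R$ by
(M1). Given $V$, compactness provides $n_0$ such that every sequence good on
$[-n_0,n_0]$ lies in $V$. Thus $\bigcap_{k=0}^n\sigma^{-k}V$ contains all
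sequences good on $[-n_0,n+n_0]$, which gives the required estimate.
\end{proof}

By (M1), a sequence $x\in Z$ lists exactly the visits of the orbit of $\pi x$ to
$\Int R$. Hence $\pi$ is a homeomorphism from $Z$ onto $K=\pi Z$, and we regard
$G$ and $\rho$ as functions on $K$. Denote by $U_\delta$ the open
$\delta$-neighborhood of $K$ in $T$.

\begin{lemma}\label{chains}
There is a constant $C$ such that, for all small $\delta$, any two points of a
connected component of $U_\delta$ are joined in $U_\delta$ by a path of length
at most $C\delta$.
\end{lemma}

\begin{proof}
There is $\varepsilon_0>0$ such that points of $K$ at distance
$\leq\varepsilon_0$ have the same symbols at the positions $-1,0,1$. Consider a
chain of points of $K$ with steps $<2\delta$, starting at $\pi x$, $x\in Z$. For
a large constant $B'$ put $n^\pm=n^\pm(x,B'\delta)$ and
$W=[x_{-n^-}\dots x_{n^+}]$. Let $q\in\pi(W\cap Z)$ and $q'\in K$ satisfy
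$|q-q'|<2\delta$. By (M3) and (\ref{vk}), their iterates stay within
$C/B'\leq\varepsilon_0$ of each other at all times in $[-n^-,n^+]$. Thus
$q'\in\pi(W\cap Z)$. The whole chain therefore lies in $\pi W$, which has
diameter $\leq C\delta$ by (M3).

In a chain with the fewest points among those with given endpoints,
non-consecutive points are at least $2\delta$ apart. Such a chain has therefore
a bounded number of points. The polygonal path through them lies in $U_\delta$,
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{perturb}]
Part (a) follows from lemma \ref{setZ} and (M2). For part (b), note first that
the sums $S^\pm$ are bounded on $Z$. By proposition \ref{expansion},
\begin{equation}\label{lip}
|\alpha(p)-\alpha(q)|\leq C|p-q|\qquad\text{for nearby }p,q\in K .
\end{equation}

We first construct a continuous field $H$ of symmetric bilinear forms on $K$
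with
\begin{equation}\label{hess}
|H-f^*H-G|\leq\varepsilon/4 ,
\end{equation}
where $(f^*H)_p=H_{fp}(Df\,\cdot\,,Df\,\cdot\,)$. Set
\begin{gather*}
H_p(e^s,e^s)=\sum_{k\geq0}G_{f^kp}(Df^ke^s,Df^ke^s),\\
H_p(e^u,e^u)=-\sum_{k<0}G_{f^kp}(Df^ke^u,Df^ke^u),\qquad
H_p(e^u,e^s)=\frac1n\sum_{k=1}^nS_k\rho(p).
\end{gather*}
The two series converge uniformly, and the corresponding components of
$H-f^*H-G$ vanish. The mixed component equals $-\frac1nS_n\rho\circ f$. So
(\ref{hess}) holds for large $n$. We fix $H$. From now on constants may depend
on $H$, but not on the small parameter $\delta$.

Our next step is to solve the problem at the scale $\delta$, at a bounded cost.
In each component $Q$ of $U_\delta$ choose a point $p_Q\in K$, and define on $Q$
\[
F_\delta(p_Q+v)=\alpha(p_Q)(v)+\tfrac12H_{p_Q}(v,v).
\]
By lemma \ref{chains} we have $|F_\delta|\leq C\delta$. By (\ref{lip}) and the
continuity of $H$,
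\[
dF_\delta=\alpha+O(\delta),\qquad D^2F_\delta=H+o(1)\qquad\text{on }K
\]
as $\delta\to0$. Fix $0<s<1$ such that $f(U_{s\delta})\subset U_\delta$ for all
small $\delta$, and put
\[
P_\delta=\tau-F_\delta\circ f+F_\delta\qquad\text{on }U_{s\delta}.
\]
On $K$ we have $dP_\delta=d\tau-f^*\alpha+\alpha+O(\delta)=O(\delta)$, by
(\ref{inv}). If $p\in K$ and $|q-p|<s\delta$, the chain rule gives, uniformly,
\[
D^2P_\delta(q)=D^2\tau(p)-(f^*H)_p-\alpha(fp)\circ D^2f(p)+H_p+o(1)
=(H-f^*H-G)_p+o(1).
\]
Therefore, for small $\delta$,
\[
|D^2P_\delta|\leq\varepsilon/2,\qquad|dP_\delta|\leq C\delta
\qquad\text{on }U_{s\delta}.
\]
By lemma \ref{chains} there is a locally constant function $\kappa_\delta$ on
$U_{s\delta}$ with $|P_\delta-\kappa_\delta|\leq C\delta^2$. Choose a smooth
function $0\leq\chi_\delta\leq1$ which equals $1$ on $U_{s\delta/4}$, vanishes
outside $U_{s\delta/2}$ and satisfies $|D^j\chi_\delta|\leq C\delta^{-j}$ for
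$j=1,2$. Put $\phi_\delta=\chi_\delta\,(P_\delta-\kappa_\delta)$. Then
\begin{equation}\label{onescale}
\tau-\phi_\delta-F_\delta\circ f+F_\delta=\kappa_\delta
\qquad\text{on }U_{s\delta/4}.
\end{equation}
The derivatives of $\chi_\delta$ vanish outside the shell
$A_\delta=\{s\delta/4\leq\dist(\cdot,K)\leq s\delta/2\}$, so that
\begin{equation}\label{cost}
\|\phi_\delta\|_{C^1}\leq C\delta,\qquad
|D^2\phi_\delta|\leq\varepsilon/2+C\,\mathbf 1_{A_\delta}.
\end{equation}

Finally we average over the scales $\delta_j=4^{-j}\delta$, $j=1,\dots,N$. Set
\[
\phi=\frac1N\sum_{j=1}^N\phi_{\delta_j},\qquad
F=\frac1N\sum_{j=1}^NF_{\delta_j},
\]
where $F$ is defined near $K$ and is then extended by means of a cutoff
function. By (\ref{onescale}), $\tau-\phi-F\circ f+F$ is locally constant near
$K$. The shells $A_{\delta_j}$ are pairwise disjoint. Hence (\ref{cost}) gives
\[
|D^2\phi|\leq\varepsilon/2+C/N,\qquad\|\phi\|_{C^1}+|F|\leq C\delta .
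\]
Taking $N$ large and $\delta$ small completes the proof.
\end{proof}

\section{Proof of non-exponential mixing}\label{mainproof}

We first show that a $C^2$-small time change can make the rate of mixing as
small as we wish.

\begin{proposition}\label{rate}
Let $(X,\Omega)$ be a conservative Anosov flow of class $C^\infty$ and let
$k\geq1$ be an integer. There are smooth functions $\beta$, arbitrarily
$C^2$-close to $1$, such that the time change by $\beta$ admits no constant $C$
with
\begin{equation}\label{decay}
|\Cor_{\Phi,\Psi}(t)|\leq Ce^{-t/k}\|\Phi\|_{C^k}\|\Psi\|_{C^k}
\quad\text{for all }t\geq0,\ \Phi,\Psi\in C^\infty(M).
\end{equation}
\end{proposition}

\begin{proof}
Fix $t_0>0$ such that $(p,t)\mapsto g_t(p)$ embeds $T\times[-3t_0,3t_0]$ in $M$.
We use $(p,t)$ as coordinates on this box. Put $\eta=t_0/\bigl(6k(k+1)\bigr)$.
Let $K$ be given by proposition \ref{perturb}, and let $\phi,F$ correspond to a
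small $\varepsilon<t_0/4$. Fix $\chi\in C_c^\infty(t_0,2t_0)$ with integral $1$
and define
\[
\beta(p,t)=1-\phi(p)\chi(t),
\]
with $\beta=1$ outside the box. Then $\|\beta-1\|_{C^2}\leq C\varepsilon$, where
$C$ does not depend on $\varepsilon$. Let $g'_t$ and $\Omega'$ be the
time-changed flow and its volume form.

By (M1), the orbit segment from $p\in K$ to $fp$ meets the support of $\phi$ at
most at its endpoints. By compactness the same is true for $p$ near $K$. The new
flow therefore runs through this segment in the time $\tau(p)-\phi(p)$. Choose a
compact neighborhood $U\subset\Int R$ of $K$ on which this holds and on which
\[
\tau-\phi=F\circ f-F+\kappa ,
\]
where $\kappa$ takes a finite number $J$ of values. Since $\tau>3t_0$, we have
$\kappa\geq t_0$.

On the set $\{p\mid p,fp,\dots,f^np\in U\}$ the sum $S_n\kappa$ takes at most
$(n+1)^J$ values. By proposition \ref{perturb}(a), one of these values, say
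$s_n\geq nt_0$, is taken on a subset $Y_n$ of area at least $ce^{-2\eta n}$.

Choose non-negative functions $\psi\in C_c^\infty(\Int R)$ and
$\psi_0\in C_c^\infty(-2,2)$, equal to $1$ on $U$ and on $[-1,1]$ respectively.
For small $\delta$ define
\[
\Phi_\delta(p,t)=\psi(p)\,\psi_0\Bigl(\frac{t+F(p)}\delta\Bigr).
\]
This function is supported in the region $|t|<t_0$, where $\beta=1$, and it
satisfies $\int\Phi_\delta\,\Omega'\leq C\delta$ and
$\|\Phi_\delta\|_{C^k}\leq C\delta^{-k}$. If $p\in Y_n$ and
$|t+F(p)|\leq\delta$, then
\[
g'_{s_n}(p,t)=\bigl(f^np,\ t+F(p)-F(f^np)\bigr),
\]
so $\Phi_\delta$ equals $1$ both at $(p,t)$ and at its image. As
$\Phi_\delta\geq0$,
\[
\int(\Phi_\delta\circ g'_{s_n})\,\Phi_\delta\,\Omega'\geq c\,\delta e^{-2\eta n}.
\]
If (\ref{decay}) were true, the left-hand side would be at most
$C\delta^2+Ce^{-nt_0/k}\delta^{-2k}$. For $\delta=e^{-3\eta n}$ our choice of
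$\eta$ would then give $ce^{-5\eta n}\leq Ce^{-6\eta n}$ for all large $n$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal B$ denote either $\mathcal A$ or the space of positive $C^2$
functions, viewed as time changes of a given smooth flow. In both cases smooth
flows are dense in $\mathcal B$. For $\mathcal A$ this is seen by approximating
$\Omega$ by smooth volume forms and the closed form $\iota_X\Omega$ by smooth
closed forms.

Let $\mathcal E_k\subset\mathcal B$ be the set of flows satisfying (\ref{decay})
with $C=k$. It is closed, because $\Cor_{\Phi,\Psi}(t)$ depends continuously on
the flow. By proposition \ref{rate} it has empty interior. Hence a generic flow
lies in no $\mathcal E_k$.

Fix such a flow. For $j\geq1$ the set
\[
\bigl\{(\Phi,\Psi)\bigm|\ |\Cor_{\Phi,\Psi}(t)|\leq je^{-t/j}
\text{ for all }t\geq0\bigr\}
\]
is closed in the Fr\'echet space $C^\infty(M)\times C^\infty(M)$. If it had an
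interior point, bilinearity would give the bound $4je^{-t/j}$ on a neighborhood
of $(0,0)$, and the flow would belong to $\mathcal E_k$ for large $k$. By
Baire's theorem some pair $(\Phi,\Psi)$ lies in none of these sets. For this
pair, $\limsup t^{-1}\log|\Cor_{\Phi,\Psi}(t)|=0$.

It remains to see that a generic flow is mixing. Two distinct periodic orbits of
a flow in $\mathcal B$ persist in a neighborhood of it. The ratio of their
periods is continuous there. It is constant on no open set, as a time change
supported near one of the orbits shows. So the ratio is irrational on a residual
subset of the neighborhood. Since $\mathcal B$ is second countable, a generic
flow has two periods with irrational ratio, and (\ref{alt}) applies.
\end{proof}

\section{Exponential mixing above $C^2$}\label{sharpproof}

In this section the flow is mixing and of class $C^r$, $r>2$. For a word $w$,
placed on an interval containing $0$, let $\Theta(w)$ be the maximum of
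$|\Delta|$ over the quadrilaterals belonging to $[w]$. It does not depend on the
placement, and it does not increase when $w$ is extended. Let $\rho(w)$ be the
sum of $\rho$ along $w$, at some point of $[w]$. We first determine the size of
$\Theta$.

\begin{proposition}\label{size}
$\Theta(w)\asymp\bigl(1+|\rho(w)|\bigr)\,m[w]$ for all words $w$.
\end{proposition}

\begin{proof}
It suffices to treat long words. Write $w=x_{-i}\dots x_j$. As the origin moves
from the left end of $w$ to the right end, the product $\lambda_{-i}\lambda_j$
passes from large to small values by bounded factors. We may therefore place $w$
so that $\lambda_{-i}\lambda_j\asymp1$. By (M3) there is $d\asymp1/\lambda_j$
such that every quadrilateral $\mathcal Q$ belonging to $[w]$ lies within $d$ of
$p=\pi x$ and has perimeter $O(d)$. Moreover $m[w]\asymp d^2$, $n^+=j+O(1)$ and
$n^-=i+O(1)$. By proposition \ref{expansion},
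\[
\alpha(p+v)=\alpha(p)+S^+v^u\,dv^s-S^-v^s\,dv^u+O(d).
\]
Hence (\ref{circ}) and Stokes' theorem give
$|\Delta|=|\rho(w)|\,\mathrm{area}(\mathcal Q)+O(d^2)$, where the area is
measured with the constant form $\omega(p)$. By (M3),
\begin{equation}\label{two}
\bigl(c|\rho(w)|-C\bigr)m[w]\leq\Theta(w)\leq C\bigl(1+|\rho(w)|\bigr)m[w].
\end{equation}
It remains to show that $\Theta(w)/m[w]$ is bounded away from zero. We have two
cases.

\smallskip\noindent\textit{Case} A: $\rho$ is not a coboundary.

By Liv\v sic's theorem \cite[Ch.~3]{PP}, $\rho$ has non-zero sum over some
periodic orbit. Let $B=(C+1)/c$, with the constants of (\ref{two}). If
$|\rho(w)|<B$, append to $w$ a connecting word and a fixed large number of
periods of this orbit. In all cases we find a word $v$ of bounded length,
possibly empty, with $|\rho(wv)|\geq B$. Then
$\Theta(w)\geq\Theta(wv)\geq m[wv]\asymp m[w]$.

\smallskip\noindent\textit{Case} B: $\rho$ is a coboundary.

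We argue as in \cite{FH}. By proposition \ref{expansion},
$|\alpha(q)-\alpha(p)|\leq C|q-p|$ for $p\in R$ and $q\in T$ near $p$. Every
orbit meets $R$ within bounded time, so $\alpha$ is Lipschitz on $M$. Thus
$d\alpha$ is a bounded invariant $2$-form with $\iota_Xd\alpha=0$. By ergodicity
it is a constant multiple of $\omega$. The constant is not zero, by
(\ref{plante}). So $|\Delta|$ is a fixed positive multiple of the area, and (M3)
concludes the proof.
\end{proof}

By proposition \ref{size} and (M2), for every $\theta<1$ close enough to $1$,
all words $u,v,w$ and all letters $j$,
\begin{equation}\label{doubling}
\Theta(uwv)\leq C\theta^{|u|+|v|}\Theta(w),\qquad\Theta(wj)\geq c\,\Theta(w)>0 .
\end{equation}

Let $\Sigma^+$ be the space of futures. An equilibrium state of the flow
corresponds to a Gibbs measure $\nu$ on $\Sigma^+$ with a normalized H\"older
potential $\varphi$, and $\tau$ is cohomologous to a H\"older function
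$\tilde\tau$ on $\Sigma^+$ (see \cite{BR}, \cite{PP}). Take $\theta$ so close to
$1$ that $\varphi$ and $\tilde\tau$ are Lipschitz for the metric
$\theta^{|\zeta\wedge\zeta'|}$, where $\zeta\wedge\zeta'$ is the longest common
prefix. Denote the Lipschitz seminorm by $|\cdot|_\theta$ and set
\[
\LL_sh(\zeta)=\sum_{\sigma\zeta'=\zeta}
e^{\varphi(\zeta')+s\tilde\tau(\zeta')}h(\zeta'),\qquad
\|h\|_b=\|h\|_\infty+|h|_\theta/|b| .
\]
The operator $\LL=\LL_0$ satisfies $\LL1=1$ and $\LL^*\nu=\nu$. We will use the
following well-known criterion (see \cite{Pol}, \cite{Dol} and
\cite[Sec.~3]{TZ}).

\begin{criterion}\label{criterion}
Suppose that the flow is mixing and that there are $a_0,b_0,B>0$ such that
$\|\LL_{a+ib}^n\|_b\leq|b|^{-1/2}$ for $|a|\leq a_0$, $|b|\geq b_0$ and
$n=\lceil B\log|b|\rceil$. Then the flow is exponentially mixing with respect to
the equilibrium state.
\end{criterion}

We are free to add a coboundary to $\tilde\tau$. For each letter $j$ fix a past
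$\xi_j$ and a future $\zeta_j$ through $j$. If $\zeta$ begins with $j$, put
\[
\Gamma(\zeta)=\sum_{k\geq1}\bigl(\tilde\tau\sigma^{-k}(\xi_j\zeta)
-\tilde\tau\sigma^{-k}(\xi_j\zeta_j)\bigr),
\]
and replace $\tilde\tau$ by $\tilde\tau+\Gamma-\Gamma\circ\sigma$. For
$\zeta,\zeta'$ beginning with $j$ and a letter $l$ preceding $j$ we then have
\begin{equation}\label{gauge}
|\tilde\tau(l\zeta)-\tilde\tau(l\zeta')|
=|\Delta(\xi_lj,\xi_j;\zeta,\zeta')|\leq\Theta(\zeta\wedge\zeta').
\end{equation}

\begin{lemma}\label{ltwo}
Let $n_0=\lceil\log|b|/\log(1/\theta)\rceil$. There are $c,C>0$ such that, for
all large $|b|$ and all $n\geq0$,
\[
\|\LL_{ib}^{n_0+n}h\|_{L^2(\nu)}\leq Ce^{-cn}\|h\|_b .
\]
\end{lemma}

\begin{proof}
All constants below are independent of $b$. Put
\[
D(w)=\theta^{|w|}+|b|\sup_{u,v}\theta^{-|u|-|v|}\Theta(uwv),\qquad
D(\zeta,\zeta')=D(\zeta\wedge\zeta'),
\]
for futures with the same first letter. Then
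$D(uwv)\leq\theta^{|u|+|v|}D(w)$, and by (\ref{doubling}) the supremum is
$\asymp\Theta(w)$. For a word $u$ of length $N$ write
\[
p_u(\zeta)=e^{S_N\varphi(u\zeta)},\qquad
\vartheta_u(\zeta)=b\,S_N\tilde\tau(u\zeta).
\]
By (\ref{gauge}) there is $C_1\geq1$, independent of $N$, with
\begin{equation}\label{branch}
\bigl|p_u(\zeta)e^{i\vartheta_u(\zeta)}-p_u(\zeta')e^{i\vartheta_u(\zeta')}\bigr|
\leq C_1D(\zeta,\zeta')\,p_u(\zeta).
\end{equation}
Let $A=8C_1$. Say that a positive function $Q$ \textit{controls} $h$ if
$|h|^2\leq Q$ and
\[
|h(\zeta)-h(\zeta')|\leq A\,D(\zeta,\zeta')\sqrt{Q(\zeta)}
\qquad\text{whenever }D(\zeta,\zeta')\leq1/A .
\]
In this case (\ref{branch}) and the Cauchy--Schwarz inequality give, for the
same pairs,
\[
|\LL_{ib}^Nh(\zeta)-\LL_{ib}^Nh(\zeta')|
\leq(A\theta^N+2C_1)\,D(\zeta,\zeta')\sqrt{\LL^NQ(\zeta)}.
\]
Thus, if $\theta^N\leq1/4$,
\begin{equation}\label{control}
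\text{every }Q'\geq\max\bigl\{|\LL_{ib}^Nh|^2,\tfrac14\LL^NQ\bigr\}
\text{ controls }\LL_{ib}^Nh .
\end{equation}

Call a word $w$ \textit{critical} if $D(w)\leq1/A$ and no proper prefix of $w$
has this property. The cylinders of the critical words partition $\Sigma^+$.
Their lengths tend to infinity with $|b|$, so (\ref{doubling}) gives $c_1>0$
such that
\begin{equation}\label{critical}
c_1\leq|b|\Theta(w)\leq1\qquad\text{for all critical }w .
\end{equation}

\begin{claim}
There are $N$ and $0<\delta<1/2$ such that, if $Q$ controls $h$ and $w$ is
critical, then $|\LL_{ib}^Nh|^2\leq(1-\delta)\LL^NQ$ on some cylinder $[wv]$
with $|v|=N$.
\end{claim}

To prove the claim, choose two pasts and two futures at which $\Theta(w)$ is
attained. Let $u,u'$ be the words of length $N$ which precede $w$ in these
pasts, and $v,v'$ those which follow $w$ in these futures. For $\zeta\in[wv]$
and $\zeta'\in[wv']$ put
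\[
\vartheta=\vartheta_u(\zeta)-\vartheta_{u'}(\zeta)
-\vartheta_u(\zeta')+\vartheta_{u'}(\zeta').
\]
Replacing the chosen futures by $\zeta,\zeta'$ changes $b\Delta$ by at most
$D(wv)+D(wv')\leq2\theta^N$. Truncating the series for $b\Delta$ after $N$ terms
changes it by $O(\theta^N)$, by (\ref{gauge}). Hence
$c_1/2\leq|\vartheta|\leq2$ if $N$ is large.

Assume that the inequality of the claim fails at some $\zeta\in[wv]$ and at some
$\zeta'\in[wv']$. For the words $y$ of length $N$ preceding $w$, put
$z_y(\zeta)=e^{i\vartheta_y(\zeta)}h(y\zeta)$ and $z=\sum_yp_yz_y=\LL_{ib}^Nh$.
At $\zeta$ we have
\[
\sum_yp_y\bigl(Q(y\zeta)-|z_y|^2\bigr)+\sum_yp_y|z_y-z|^2
=\LL^NQ-|z|^2<2\delta|z|^2,
\]
and likewise at $\zeta'$. All terms on the left are non-negative, and
$p_y\geq c^N$. If $\delta$ is small in terms of $N$, it follows that
$|z_y/z-1|\leq\theta^N$ at both points and that $Q(y\zeta)\leq4|h(y\zeta)|^2$.
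Since $Q$ controls $h$, we also get $|h(y\zeta')/h(y\zeta)-1|\leq2\theta^N$.
Therefore
\[
e^{i\vartheta}=\frac{z_u(\zeta)\,z_{u'}(\zeta')}{z_{u'}(\zeta)\,z_u(\zeta')}
\cdot\frac{h(u\zeta')\,h(u'\zeta)}{h(u\zeta)\,h(u'\zeta')}=1+O(\theta^N).
\]
For large $N$ this contradicts $c_1/2\leq|\vartheta|\leq2$, and the claim is
proved.

Now let $\|h\|_b\leq1$. By (\ref{branch}) and the choice of $n_0$, the function
$Q_0=1$ controls $\LL_{ib}^{n_0}h$. By the claim and (\ref{control}),
$\LL_{ib}^{n_0+kN}h$ is controlled by
\[
Q_k=(1-\delta\mathbf 1_{E_k})\,\LL^NQ_{k-1},
\]
where $E_k$ is a union of cylinders $[wv]$, $|v|=N$, one for each critical word
$w$. Thus
\[
\int|\LL_{ib}^{n_0+nN}h|^2\,d\nu\leq\int Q_n\,d\nu
=\int\prod_{k=1}^n\bigl(1-\delta\mathbf 1_{E_k}(\sigma^{kN}\zeta)\bigr)\,d\nu(\zeta).
\]
Let $t_k(\zeta)$ be the position of the last letter of the critical word which
begins at position $kN$. This is a stopping time. The event
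$\sigma^{kN}\zeta\in E_k$ is determined by the letters up to position $t_k+N$.
By the Gibbs property its conditional probability, given the letters up to
position $t_k$, is at least a constant $c_2>0$.

There is a constant $l$ such that $t_{k+l}\geq t_k+N$. Indeed, the word
occupying $[kN,t_k+N]$ has $D\geq c_1c^N$, by (\ref{critical}) and
(\ref{doubling}). If $t_{k+l}<t_k+N$, this word would contain a critical word
preceded by $lN$ letters, so it would have $D\leq\theta^{lN}$. This is
impossible for large $l$. Keeping only the factors whose index is a multiple of
$l$ and conditioning successively, we get
$\int Q_n\,d\nu\leq(1-\delta c_2)^{\lfloor n/l\rfloor}$. The lemma follows,
since $\LL_{ib}$ does not increase the $L^2(\nu)$ norm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
We verify criterion \ref{criterion}. Recall the standard inequalities
(\cite[Ch.~2]{PP})
\[
|\LL_{ib}^nh|_\theta\leq C|b|\,\|h\|_\infty+\theta^n|h|_\theta,\qquad
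\LL^n|h|\leq\int|h|\,d\nu+Ce^{-cn}\bigl(\|h\|_\infty+|h|_\theta\bigr).
\]
The first shows that the norms $\|\LL_{ib}^n\|_b$ are uniformly bounded. Apply
lemma \ref{ltwo}, then the second inequality, and then the first, each for a
number of steps which is a large multiple of $\log|b|$. We obtain $B$ such that
$\|\LL_{ib}^n\|_b\leq|b|^{-1}$ for large $|b|$ and all
$n\geq\frac12B\log|b|$.

Now let $n=\lceil B\log|b|\rceil$. The function
$s\mapsto\log\|\LL_s^n\|_b$ is subharmonic on the disc $|s-ib|\leq1$. It is at
most $C\log|b|$ on this disc, and at most $C-\log|b|$ on its vertical diameter.
In each half-disc, the harmonic measure of the semicircle seen from $a+ib$ is
$O(|a|)$. Hence $\|\LL_{a+ib}^n\|_b\leq C|b|^{-1+C|a|}\leq|b|^{-1/2}$ for small
$|a|$ and large $|b|$, as required.
\end{proof}

\section{Applications}\label{applications}

We now turn to the two classes listed in the introduction.

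\subsection{Time changes of geodesic flows}

\begin{corollary}
Let $Y$ be a closed surface with a smooth metric of negative curvature. Every
$C^2$ time change of its geodesic flow is mixing. A generic one is slowly
mixing, and every time change of class $C^r$, $r>2$, is exponentially mixing.
\end{corollary}

\begin{proof}
A three-dimensional Anosov flow which is a suspension lives on a torus bundle
over the circle, whose fundamental group is solvable. The fundamental group of
the unit tangent bundle of $Y$ surjects onto $\pi_1(Y)$, so it is not solvable.
By the alternative recalled in section \ref{prelim}, every time change is
mixing. The other assertions follow from theorems \ref{main} and \ref{sharp}.
\end{proof}

\subsection{Suspensions of toral automorphisms}

\begin{corollary}
For $n=3$ and for every $n\geq5$ there is a slowly mixing $C^2$ Anosov flow,
preserving a $C^2$ volume form, on a closed manifold of dimension $n$.
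\end{corollary}

\begin{proof}
Let $M$ be the mapping torus of a hyperbolic matrix $A\in SL(2,\mathbb Z)$. By
theorem \ref{main} and its proof, there is a positive $\beta\in C^2(M)$ such
that the time change of the suspension flow by $\beta$ is slowly mixing and has
two periods with irrational ratio. This settles the case $n=3$.

For $n\geq5$ choose a hyperbolic matrix $A'\in SL(n-3,\mathbb Z)$. The mapping
torus $M'$ of $A\times A'$ fibers over $M$. Change the time of its suspension
flow by the pull-back of $\beta$. The resulting flow is a $C^2$ Anosov flow with
a $C^2$ invariant volume form, and it has the flow on $M$ as a measure
preserving factor. The fixed point $0$ of $A'$ provides an invariant copy of $M$
in $M'$, so the flow is mixing by (\ref{alt}). The pull-backs of the functions
$\Phi,\Psi$ from $M$ have the same correlations as $\Phi,\Psi$, and so the flow
is slowly mixing.
\end{proof}

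\begin{remark}
The flows of proposition \ref{rate} are smooth, so those which are mixing are
exponentially mixing. The proposition shows that their rates have no positive
lower bound in any $C^2$-neighborhood of a smooth conservative flow. Theorems
\ref{main} and \ref{sharp} determine the critical smoothness for conservative
flows in dimension three. We do not determine it for dissipative flows or in
higher dimensions.
\end{remark}

\end{document}
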